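\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hv}{H_{\rm vib}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]

\title{Long time stability of two-temperature states\\
in a gas of diatomic molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Boltzmann and Jeans conjectured that fast molecular vibrations exchange
energy with translations so slowly that a classical gas can keep two
different temperatures for an enormous time. For a three-dimensional gas
with a smooth, nonnegative interaction of finite range, we prove that this
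freezing occurs in the thermodynamic limit.

An extensive resonant normal form first gives an almost conserved
correction of the vibrational energy. With it we build states having two
arbitrary temperatures and a small but fixed density.

These states are then shown to be almost stationary for times
$\exp(c\,\omega^\alpha)$, where $\omega$ is the vibrational frequency and
the constants do not depend on the volume. The main step is a bound on the
molecular velocities which is polynomial in time and holds out of
equilibrium.
\end{abstract}

\section{Introduction and statement of the results}

We study a gas of $N$ diatomic molecules on the torus
$\Lambda=(\R/\ell\mathbb Z)^3$, $\ell\ge10$, with Hamiltonian
\begin{equation}\label{e.H}
H=\sum_{i=1}^N\Big(\frac{|p_i|^2}{2}+h_i\Big)+U,\qquad
h_i=\frac{\eta_i^2+\omega^2\xi_i^2}{2},\qquad
U=\sum_{i<j}\phi(q_i-q_j,\xi_i,\xi_j).
\end{equation}
Here $q_i\in\Lambda$ is the centre of the $i$-th molecule, $\xi_i\in\R$ is
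the elongation of its bond, and $p_i,\eta_i$ are the conjugate momenta.
Rotations are neglected, as in the usual breathing sphere model. The
potential satisfies $\phi(q,\xi,\xi')=\phi(-q,\xi',\xi)$ and
\begin{itemize}
\item[(H1)] $\phi\ge0$, $\phi=0$ for $|q|\ge1$, and $\phi\ge c_0$ for
$|q|\le d_0$, for some $c_0,d_0\in(0,1)$;
\item[(H2)] $|d^j\phi|\le C_0^{j+1}(j!)^s$ for all $j\ge0$, for some $C_0$
and some $s>1$;
\item[(H3)] $\partial_\xi\phi=0$ for $|\xi|\ge1$.
\end{itemize}
An example is $\varphi(q)g(\xi)g(\xi')$, with $\varphi$ an even Gevrey bump
and $g$ a positive Gevrey function whose derivative is supported in
$[-1,1]$. The potential is not assumed to be small.

Boltzmann \cite{Bol} and Jeans \cite{Jea} proposed that, for large
$\omega$, the vibrational energy $\Hv=\sum_ih_i$ needs an exponentially
long time to come to equilibrium with the translations. Benettin, Galgani
and Giorgilli \cite{BGG} proved this for a fixed number of molecules, with
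a threshold for $\omega$ that grows with $N$. A real gas has a fixed
$\omega$ and an arbitrarily large $N$. To our knowledge, it has remained
open whether the freezing survives in this limit, at positive density and
temperature.

Our starting point is the scheme used by Paleari and Penati \cite{PP} for
breathers in a chain of identical oscillators. A resonant normal form, with
estimates independent of the length of the chain, turns the harmonic energy
into a second almost conserved quantity. A breather then lives long because
it is an extremum of one of the two quantities at a fixed value of the
other. We move this scheme from orbits to probability measures. The role of
the breather is taken by the state that maximizes the entropy at fixed mean
values of $N$, of $H$ and of the almost conserved vibrational energy.

Some notation is needed for the statement. Fix two inverse temperatures
$\beta,\beta'>0$ and an activity $z>0$. Let $\mathsf m$ be the one-molecule
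measure which is Lebesgue measure in $q$ and, in the other variables, the
Gaussian probability proportional to $\exp(-\beta|p|^2/2-\beta'h)$. To a
function $G$ of the configuration we associate the grand canonical state
\begin{equation}\label{e.nu}
d\nu_G=\frac1{\Xi_G}\,\frac{z^N}{N!}\,
e^{-\beta U-(\beta'-\beta)G}\,d\mathsf m^{\otimes N},\qquad N=0,1,2,\dots
\end{equation}
For each $N$, its Liouville density is proportional to
$\exp(-\beta H-(\beta'-\beta)(\Hv+G))$. Thus $\nu_0$ is the usual state
with translational temperature $1/\beta$ and vibrational temperature
$1/\beta'$.

We write $\Phi^t$ for the flow of \eqref{e.H}, and measure a configuration
$x$ by
\[
\Ec(x)=N+\sum_ie_i,\qquad e_i=\tfrac12|p_i|^2+h_i .
\]
Note that $\Ec\le N+H\le C\Ec^2$. A \emph{local observable} is a symmetric
function $f$ of the configuration, of class $C^1$ for each $N$, which is
unchanged when molecules with $|q_i|\ge2$ are removed and satisfies
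$|f|+|\nabla f|\le\Ec^2$. The gradient refers to the variables
$(q,p,\omega\xi,\eta)$.

\begin{theorem}\label{t.main}
Assume {\rm(H1)--(H3)}, fix $\beta,\beta'>0$ and set $\alpha=1/(2s+8)$.
There exist $c,\omega_*>0$, depending only on $\phi,\beta,\beta'$, with the
following property. For all $\omega\ge\omega_*$ and $\ell\ge10$ there is a
smooth, translation invariant function $G$ with
\[
|G|\le2\omega^{-1/2}N
\]
such that, for every $0<z\le10^{-3}$, the state $\nu=\nu_G$ has mean
density between $z/2$ and $100z$, and every local observable satisfies
\begin{equation}\label{e.main}
\big|\E f(\Phi^tx)-\E f(x)\big|\le e^{-c\omega^\alpha}
\qquad\text{for }\ |t|\le T_\omega:=e^{c\omega^\alpha}.
\end{equation}
Here $\E$ is the expectation with respect to $\nu$.
\end{theorem}

The consequence for the two temperatures is the following. We denote by
$\nu^t$ the law of $\Phi^tx$ and by $S(\cdot|\cdot)$ the relative entropy.

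\begin{corollary}\label{c.temp}
There is $C=C(\phi,\beta,\beta')$ such that, for $|t|\le T_\omega$,
\[
|\E\Hv(\Phi^tx)-\E\Hv(x)|\le Ce^{-c\omega^\alpha}|\Lambda|,\qquad
S(\nu^t|\nu_0)\le C\omega^{-1/2}|\Lambda|,
\]
and
\[
\E\Big|\sum_i\Big(|p_i(t)|^2-\frac3\beta\Big)\Big|
+\E\Big|\sum_i\Big(\eta_i(t)^2-\frac1{\beta'}\Big)\Big|
\le C\big(\omega^{-1/4}+|\Lambda|^{-1/2}\big)|\Lambda| .
\]
\end{corollary}

We first comment on the parameters. Neither $\omega_*$ nor $T_\omega$
depends on $\ell$, so the volume may be sent to infinity with $\omega$ and
$z$ fixed. The difference $\beta-\beta'$ need not be small, so the state is
macroscopically far from equilibrium. The density does not shrink as
$\omega$ grows.

Let us describe the proof. Theorem~\ref{t.nf} provides $F=\Hv+G$, whose
time derivative $\dot F$ is a sum over the clusters of interacting
molecules. The contribution of a cluster is exponentially small unless the
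cluster is exceptionally large or energetic. This is enough as long as the
volume is below a certain exponential of $\omega^\alpha$. In a larger
volume exceptional clusters are certainly present. They convert vibrational
energy into translational energy, and one has to exclude that their effect
spreads quickly through the gas. Since $\nu$ is not invariant, Gibbs
estimates are available only at time zero.

We therefore prove a deterministic result, Proposition~\ref{p.vel}: if the
initial energy density is bounded, the velocities grow at most like a power
of time. An observable at time $t$ is then almost independent of the
molecules that start farther away than a power of $t$. The contribution of
these distant molecules cancels exactly, because $\dot F$ is odd under the
reversal of the momenta of each cluster.

The closest earlier result is \cite{BGG}. It covers every initial datum of
bounded total energy and, for analytic potentials, gives times exponential
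in $\omega$ itself, but it is not uniform in $N$. Bambusi and Giorgilli
\cite{BG} treated infinitely many degrees of freedom at finite total
energy, and the stability theorem of \cite{PP} also assumes a small total
energy. Adiabatic invariants at finite energy \emph{per particle} were
obtained by Carati \cite{Car}, Carati and Maiocchi \cite{CM}, Giorgilli,
Paleari and Penati \cite{GPP}, and Maiocchi \cite{Mai}. These works concern
lattices, and they control fluctuations in the invariant Gibbs state.
Prethermalization theorems such as \cite{ADHH,Mor} allow states far from
equilibrium, but require a lattice with bounded local energy.
Theorem~\ref{t.main} deals at once with moving particles, unbounded
energies, a state far from equilibrium and an arbitrary volume. The idea of
inserting a corrected conserved quantity in a Gibbs weight comes from the
prethermalization literature; see \cite{ADHH,HL}.

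The dynamical part has its own history. We take the weighted energies and
the comparison of partial dynamics from Lanford \cite{Lan} and from Fritz
and Dobrushin \cite{FD}. In three dimensions a ball of radius $R$ holds an
energy of order $R^3$, so conservation of energy allows speeds of order
$R^{3/2}$ and the estimates do not close. Caglioti, Marchioro and
Pulvirenti \cite{CMP} overcame this on bounded time intervals, by using the
fact that a fast particle meets each slow one only briefly. A polynomial
dependence on time requires a power of $R$ strictly smaller than one. We
gain it in two ways. The energy of the slow molecules cannot follow a fast
one, and the exchanges between fast molecules that travel together cancel
in an exponential moment. The latter device is related to the propagation
of moments in kinetic theory \cite{LP} and to Povzner's symmetrization.

We close with the limits of the result. It concerns the corrected state
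$\nu_G$. This state has the same two temperatures as $\nu_0$, up to the
error in Corollary~\ref{c.temp}, but we do not prove that $\nu_0$ itself
persists. Attractive wells and singular cores are not covered. The exponent
$\alpha$ is not optimized; for analytic forces the Landau--Teller
computation \cite{LT} suggests $2/3$.

Here is the plan. Section~\ref{s.nf} builds the normal form.
Section~\ref{s.stab} states the two dynamical Propositions and derives the
Theorem and the Corollary from them. The Propositions are proved in the
Appendix.

\section{Background: an extensive resonant normal form for the gas}
\label{s.nf}

In a chain, extensivity is expressed through the cyclic symmetry
\cite{GPP,PP}. In a gas the neighbours of a molecule change with time, and
we use additivity over clusters in its place. In this Section $C$ denotes
constants that depend only on $\phi$.

\subsection{Extensivity}

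\paragraph{Clusters.} We write $i\sim j$ if $i\ne j$ and $|q_i-q_j|\le1$.
The connected components of this graph are the \emph{clusters} of the
configuration. Two configurations are \emph{separated} if all the distances
between a centre of one and a centre of the other exceed $1$. This is an
open condition.

\paragraph{Extensive functions.} All our functions are defined for every
number of molecules.

\begin{definition}
A smooth, symmetric, translation invariant function $A$ is
\emph{extensive} if $A(x\cup y)=A(x)+A(y)$ whenever $x$ and $y$ are
separated.
\end{definition}

Thus $A(x)=\sum_KA(K)$, where $K$ runs over the clusters of $x$. The
functions $U$, $H$ and $\Hv$ are extensive. Since separation is an open
condition, the Poisson bracket of two extensive functions is extensive.

\paragraph{Time reversal.} A function is called \emph{even} or \emph{odd}
according to its behaviour under $(p,\eta)\mapsto(-p,-\eta)$. This map
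reverses the sign of Poisson brackets. Hence the bracket of two even
functions is odd, and the bracket of an even function with an odd one is
even.

\subsection{Resonant normal form}

\subsubsection{Preliminary linear transformation}

Let $\omega\ge1$. In the canonical variables $a_i=\sqrt\omega\,\xi_i$,
$b_i=\eta_i/\sqrt\omega$ we have
\[
H=\omega I+H_1,\qquad I=\sum_iI_i,\qquad
I_i=\frac{a_i^2+b_i^2}2=\frac{h_i}\omega,\qquad
H_1=\sum_i\frac{|p_i|^2}2+U .
\]
In this Section differentials and their operator norms refer to the
Euclidean structure of the variables $(q,p,a,b)$. The flow $R_\theta$ of
$I$ rotates all the planes $(a_i,b_i)$ by the same angle. It is an isometry
which preserves $\Ec$ and does not move the centres. Put $Df=\{f,I\}$ and
\[
\Pi f=\frac1{2\pi}\int_0^{2\pi}f\circ R_\theta\,d\theta,\qquad
D^{-1}f=\frac1{2\pi}\int_0^{2\pi}(\theta-\pi)\,f\circ R_\theta\,d\theta .
\]
Then $DD^{-1}=1-\Pi$ and $D\Pi=0$. These operators preserve extensive
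functions, and $D$ and $D^{-1}$ exchange even and odd functions.

\subsubsection{The formal integral}

We use a Lie series with a single generating function, as in \cite{Hor}.

\begin{lemma}\label{l.formal}
There are smooth functions $f_{i,k}$, $k\ge0$, with $f_{i,0}=I_i$, such
that:
\begin{itemize}
\item[(i)] the sums $F_k=\sum_if_{i,k}$ satisfy $DF_{k+1}+\{F_k,H_1\}=0$;
\item[(ii)] $f_{i,k}$ is even, translation invariant, covariant under
relabelling, and unchanged when the clusters not containing $i$ are
removed;
\item[(iii)] $|f_{i,1}|\le C\Ec^{3/2}/\omega$ and, for $k\ge1$,
\[
|f_{i,k}|+|df_{i,k}|\le\Ec\,(C_1k^{2s}\Ec^2)^k ,
\]
where $C_1$ depends only on $\phi$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eps$ be a formal parameter, $\chi=\sum_{k\ge1}\eps^k\chi_k$ and
$Lf=\{f,\chi\}$. Since $LI=-D\chi$,
\[
e^L(I+\eps H_1)=I-D\chi+\Psi,\qquad
\Psi=e^L(\eps H_1)-\sum_{j\ge2}\frac1{j!}L^{j-1}D\chi .
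\]
The coefficient $\Psi_k$ involves only $\chi_1,\dots,\chi_{k-1}$, so we may
define $\chi_k=D^{-1}\Psi_k$ recursively. Then $e^L(I+\eps H_1)=I+\Pi\Psi$
commutes with $I$. We define $f_{i,k}$ by
$e^{-L}I_i=\sum_k\eps^kf_{i,k}$. As $e^{-L}$ preserves brackets, $e^{-L}I$
commutes with $I+\eps H_1$, which is (i).

By induction, $\Psi_k$ is even and extensive and $\chi_k$ is odd and
extensive. Where $x$ and $y$ are separated, the bracket of a function of
$x$ with an extensive function is computed as if $y$ were absent. This
gives (ii). Moreover $f_{i,1}=D^{-1}\{H_1,I_i\}$ and
$\{H_1,I_i\}=\omega^{-1}\eta_i\partial_{\xi_i}U$, which gives the first
bound in (iii).

For the second bound, fix $k\ge1$ and a configuration $x$, and let
$m=k+2$. By (H2), each pair term of $U$ has $j$-th differential bounded by
$C_2^{j+1}(j!)^s$, with $C_2\ge1$. Put $\rho=m^{1-s}/(2C_2)$ and
\[
\|f\|_n=\sup_\theta\sum_{j=0}^n\frac{\rho^j}{j!}\,|d^jf(R_\theta x)|,
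\qquad 0\le n\le m .
\]
Since $(j!)^{s-1}\le m^{(s-1)j}$ for $j\le m$, we have
$\|H_1\|_m\le C\Ec^2$. Also $\|I_i\|_m\le C\Ec$. The operators $D^{-1}$ and
$1-\Pi$ have norm at most $2$, and Leibniz' rule gives
\[
\|\{f,g\}\|_{n-1}\le B\|f\|_n\|g\|_n,\qquad B=(m/\rho)^2\le Ck^{2s}.
\]

For a series $f$ without constant term, let
$\hat f=\sum_{j=1}^k\eps^j\|f_j\|_{m-j}$. We write $\ll$ for
coefficientwise inequality up to order $k$. Then
$\widehat{\{f,g\}}\ll B\hat f\hat g$. With $y=2B\hat\Psi$ we have
$B\hat\chi\ll y$ and $B\widehat{D\chi}\ll y$, and therefore
\[
y\ll ue^y+2y(e^y-1),\qquad u=2B\|H_1\|_m\,\eps .
\]
The equation $Y=ue^Y+2Y(e^Y-1)$ has a solution $Y(u)$ analytic at $u=0$,
with $Y(0)=0$. Each coefficient on its right side involves only
coefficients of $Y$ of lower order, so $y\ll Y$ by induction. Hence the
coefficient of $\eps^k$ in $e^y$ is at most $(Ck^{2s}\Ec^2)^k$.

Finally, the bracket with $I_i$ costs one more derivative. So the
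coefficient of $\eps^j$ in $L^nI_i$, measured in $\|\cdot\|_{m-1-j}$, is at
most $\|I_i\|_m$ times the corresponding coefficient of $y^n$. Thus
$\|f_{i,k}\|_1\le C\Ec(Ck^{2s}\Ec^2)^k$. Since $\rho^{-1}\le C^k$, (iii)
follows.
\end{proof}

\subsubsection{Normal form Theorem}

The order of the truncation and the small parameter are
\[
r=\lfloor\omega^\alpha\rfloor,\qquad \mu=C_1r^{2s+2}/\omega .
\]
As $\omega\to\infty$ we have $\mu\to0$. We also have $r^5=o(\omega^{1/2})$,
because $\alpha<1/10$.

\begin{theorem}\label{t.nf}
Let $\delta>0$, and let $\omega$ be large depending on $\phi$ and $\delta$.
There is an even extensive function $G$, with $|G|\le2\omega^{-1/2}N$, such
that for $F=\Hv+G$ the odd extensive function $\dot F=\{F,H\}$ satisfies
\begin{equation}\label{e.Fdot}
|\dot F(K)|\le e^{-\delta r/2}\,e^{\delta\Ec(K)}
\qquad\text{for every cluster }K .
\end{equation}
\end{theorem}

\begin{proof}
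Choose a smooth $\Theta$ with $\Theta(u)=u$ for $|u|\le\omega^{-1/2}$,
$|\Theta|\le2\omega^{-1/2}$ and $|\Theta'|\le1$. Set
\[
g_i=\sum_{k=1}^r\omega^{1-k}f_{i,k},\qquad G=\sum_i\Theta(g_i).
\]
By Lemma~\ref{l.formal}(ii), $G$ is even and extensive. To prove
\eqref{e.Fdot} we apply the Lemma to the system formed by $K$ alone, for
which $|dH_1|\le C\Ec^2$ and $|dH|\le C\omega\Ec^2$.

Suppose first that $\Ec\le r$. Then
\[
|g_i|\le\frac{Cr^{3/2}}\omega
+\frac{Cr^5}\omega\sum_{k=2}^rk^{4s}\mu^{k-2}<\omega^{-1/2}.
\]
So $F=\sum_{k=0}^r\omega^{1-k}F_k$ near $K$, and Lemma~\ref{l.formal}(i)
gives $\dot F=\omega^{1-r}\{F_r,H_1\}$. Hence
$|\dot F|\le C\omega r^4\mu^r\le e^{-\delta r/2}$.

Suppose now that $\Ec>r$. For $1\le k\le r$,
\[
(C_1k^{2s}\Ec^2/\omega)^k\le(\sqrt\mu\,\Ec/r)^{2k}\le e^{2\sqrt\mu\,\Ec}.
\]
Therefore
\[
|\dot F|\le|\{\Hv,H\}|+\sum_i|dg_i|\,|dH|
\le C\omega^2\Ec^5e^{2\sqrt\mu\,\Ec}\le e^{\delta\Ec/2},
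\]
where we used $\omega\le(2\Ec)^{1/\alpha}$ and $\mu\to0$. This implies
\eqref{e.Fdot}.
\end{proof}

\section{Stability of the two-temperature states}\label{s.stab}

From now on $\delta=\min\{1,\beta,\beta'\}/8$, the function $G$ is given by
Theorem~\ref{t.nf}, and $\nu=\nu_G$. We take $\omega$ so large that
$|(\beta'-\beta)G|\le N$. Constants may now depend on $\phi,\beta,\beta'$,
but never on $\omega,\ell,z$.

\subsection{Estimates at time zero}

\begin{lemma}\label{l.clusters}
Let $z\le10^{-3}$, and let $K_i$ be the cluster of the molecule $i$. For
every unit cube $\Delta$,
\begin{equation}\label{e.clusters}
\E\sum_{i:\,q_i\in\Delta}e^{4\delta\Ec(K_i)}\le100z .
\end{equation}
Moreover $z/2\le\E N/|\Lambda|\le100z$. The same bounds hold for $\nu_0$.
\end{lemma}

\begin{proof}
The function $\mathcal U=\beta U+(\beta'-\beta)G$ is extensive and
$\mathcal U\ge-N$. Hence, for symmetric $u\ge0$,
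\begin{equation}\label{e.sum}
\E\sum_Ku(K)=\sum_{n\ge1}\frac{z^n}{n!}\int_{y\ \rm connected}
u(y)\,e^{-\mathcal U(y)}P(y)\,d\mathsf m^{\otimes n}(y),
\end{equation}
where $P(y)\le1$ is the $\nu$-probability that the configuration is
separated from $y$.

A connected graph contains one of the $n^{n-2}$ trees on $n$ vertices. So
the connected positions with one marked centre in $\Delta$ have total
volume at most $n^{n-1}(4\pi/3)^{n-1}$. The Gaussian average of
$e^{4\delta(1+e_i)}$ is at most $e^{1/2}2^{5/2}$. Using
$n^{n-1}\le e^nn!$ and $e^{-\mathcal U}\le e^n$, the left side of
\eqref{e.clusters} is at most
\[
\frac3{4\pi}\sum_{n\ge1}(290z)^n\le100z .
\]
In particular the mean density is at most $100z\le1/10$. For a single
molecule $y$ this gives $P(y)\ge1/2$, while $\chi=0$ and so
$\mathcal U(y)=0$. The term $n=1$ of \eqref{e.sum} then gives the lower
bound on the density.
\end{proof}

\subsection{Propagation of disturbances}

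The next two statements are deterministic. Write $\phi_{jk}$ for the
interaction energy of the pair $j,k$, and put
$\epsilon_j=1+e_j+\frac12\sum_{k\ne j}\phi_{jk}$.

\begin{definition}
A configuration is \emph{$Q$-regular} if $N\le e^Q$ and
$\sum_{q_j\in\Delta}\epsilon_j\le Q$ for every unit cube $\Delta$.
\end{definition}

Since $\phi\ge0$, this property is preserved when molecules are removed.

\begin{proposition}\label{p.vel}
There are a numerical constant $\kappa\ge5$ and $Q_*=Q_*(\phi)$ such that
the following holds. Let $Q\ge Q_*$, $1\le\omega\le Q$, and let the initial
configuration be $Q$-regular. Then for $|t|\le Q$ all the speeds
$|p_j(t)|$ are at most $Q^\kappa$, and every ball of radius $1$ contains at
most $Q^{2\kappa}$ centres.
\end{proposition}

\begin{proposition}\label{p.loc}
Let $Q$ and $\omega$ be as above, with $Q_*$ increased if necessary. Let
$x'$ be $Q$-regular, and let $x$ consist of the molecules of $x'$ with
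$|q_j|\le Q^{5\kappa}$. Then, for every local observable and $|t|\le Q$,
\[
|f(\Phi^tx)-f(\Phi^tx')|\le e^{-Q}\,(N+H)(x')^2 .
\]
\end{proposition}

Both proofs are given in the Appendix.

\subsection{Long time stability: proof of Theorem \ref{t.main}}

The flow preserves $N$, $H$ and the Liouville measure. Differentiating the
transported density and changing variables, we obtain
\begin{equation}\label{e.duhamel}
\E f(\Phi^tx)-\E f(x)
=(\beta'-\beta)\int_0^t\E\big[f(\Phi^{t'}x)\,\dot F(x)\big]\,dt' .
\end{equation}
Fubini's theorem applies because $|f\circ\Phi^{t'}|\le(N+H)^2$ and $\dot F$
belong to $L^2(\nu)$, by \eqref{e.moments} below. We estimate the integrand
at a fixed time, again called $t$, with $|t|\le T_\omega$. We take
$c=\delta/(200\kappa)$.

Let $Q_k=2^k$ and $L_k=Q_k^{5\kappa}$, and let $B_k$ be the ball
$|q|\le L_k$ in $\Lambda$. Let $x^k$ consist of the molecules of $x$ with
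centre in $B_k$, so that $x^k=x$ for large $k$. Define
\[
f_k(x)=f(\Phi^tx^k),\qquad \mathcal W_k=(N+H)(x^k),\qquad
S_k=\sum_{K\text{ meets }B_k}\dot F(K),
\]
where $K$ runs over the clusters of $x$. We have $|f_k|\le\mathcal W_k^2$.
A unit cube meets at most eight clusters, and $B_k$ is covered by $CL_k^3$
unit cubes. So \eqref{e.Fdot} and \eqref{e.clusters} give
\begin{equation}\label{e.moments}
\|\mathcal W_k\|_{L^8(\nu)}\le CL_k^3,\qquad
\|S_k\|_{L^2(\nu)}\le CL_k^3\,e^{-\delta r/2}.
\end{equation}

Consider the map that reverses the momenta $(p,\eta)$ in all the clusters
that do not meet $B_k$. It preserves $\nu$, because $U$ and $G$ are even
and extensive. It leaves $x^k$ unchanged, and it reverses the sign of
$\dot F-S_k$. Hence
\[
\E[u\,\dot F]=\E[u\,S_k]
\qquad\text{for every square integrable function $u$ of $x^k$.}
\]
Let $k_0$ be the smallest integer with $Q_{k_0}\ge T_\omega$. For large
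$\omega$ we have $Q_{k_0}\ge\max\{\omega,Q_*\}$. Telescoping,
\begin{equation}\label{e.tele}
\E\big[f(\Phi^tx)\dot F\big]
=\E[f_{k_0}S_{k_0}]+\sum_{k\ge k_0}\E\big[(f_{k+1}-f_k)S_{k+1}\big].
\end{equation}

Let $\mathcal G_k$ be the event that every cluster meeting $B_{k+1}$ has
$\Ec(K)\le Q_k^{1/3}$. By \eqref{e.clusters}, its complement has
probability at most $CL_{k+1}^3\exp(-4\delta Q_k^{1/3})$. On
$\mathcal G_k$, the configuration $x^{k+1}$ has
$\sum\epsilon_j\le CQ_k^{2/3}$ in every unit cube, and it has at most
$CQ_kL_{k+1}^3$ molecules. So it is $Q_k$-regular when $\omega$ is large.
We use Proposition~\ref{p.loc} on $\mathcal G_k$ and H\"older's inequality
on the complement, and find
\[
\|f_{k+1}-f_k\|_{L^2(\nu)}
\le CL_{k+1}^6\Big(e^{-Q_k}+L_{k+1}^{3/4}\,e^{-\delta Q_k^{1/3}}\Big).
\]
By \eqref{e.moments}, the series in \eqref{e.tele} is then at most
$Ce^{-\delta r/2}$ in absolute value, and the first term is at most
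$CL_{k_0}^9e^{-\delta r/2}$. Since $Q_{k_0}\le2T_\omega$, identity
\eqref{e.duhamel} yields
\[
|\E f(\Phi^tx)-\E f(x)|\le C\,T_\omega^{45\kappa+1}e^{-\delta r/2}
\le Ce^{-\delta\omega^\alpha/4}.
\]
This is less than $e^{-c\omega^\alpha}$ for large $\omega$. The bounds on
the density are in Lemma~\ref{l.clusters}.\qed

\subsection{The two temperatures: proof of Corollary \ref{c.temp}}

Let $\vartheta$ be a smooth function supported in the unit ball, with
integral one. A fixed multiple of $\sum_i\vartheta(q_i)h_i$ is a local
observable. By translation invariance, the expectation of this sum at time
$t$ is $\E\Hv(\Phi^tx)/|\Lambda|$. The first estimate thus follows from
\eqref{e.main}.

Conservation of $N$, $H$ and the Liouville measure gives
\[
S(\nu^t|\nu_0)=\log\frac{\Xi_0}{\Xi_G}
+(\beta'-\beta)\,\E\big[\Hv(\Phi^tx)-\Hv(x)-G(x)\big].
\]
By Jensen's inequality the logarithm is at most
$|\beta'-\beta|\int|G|\,d\nu_0$. The second estimate follows from the
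first, from $|G|\le2\omega^{-1/2}N$ and from Lemma~\ref{l.clusters}.

Finally, let $X$ be either of the two sums in the last estimate. Under
$\nu_0$ and given $N$, the momenta are independent Gaussian variables. So
there are $\lambda_0$ and $C$ such that
$\int e^{\lambda|X|-C\lambda^2N}d\nu_0\le2$ for $0<\lambda\le\lambda_0$.
The entropy inequality
$\int Z\,d\nu^t\le S(\nu^t|\nu_0)+\log\int e^Zd\nu_0$ gives
\[
\int|X|\,d\nu^t\le\frac{S(\nu^t|\nu_0)+\log2}\lambda+C\lambda|\Lambda| .
\]
It remains to choose
$\lambda=\frac12\lambda_0(\omega^{-1/4}+|\Lambda|^{-1/2})$.\qed

\section{Appendix}

Here $C$ depends only on $\phi$. By time reversal it suffices to consider
$t\ge0$.

\subsection{Proof of Proposition \ref{p.vel}}

We lift the system to a periodic one in $\R^3$. Unless stated otherwise,
indices run over all the periodic images.

\paragraph{Two preliminary inequalities.} For a set $S$ of molecules, put
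\[
n_j^S=\#\{k\in S:k\sim j\},\qquad
\epsilon_j^S=1+e_j+\tfrac12\sum_{k\in S\setminus\{j\}}\phi_{jk}
\le\epsilon_j .
\]
We omit $S$ when it contains all the molecules. Partition space into equal
cubes of diameter $d_0$. By (H1), if a cube contains $n$ molecules of $S$,
then their $\epsilon_j^S$ add up to at least $n^2/C$. This has two
consequences. First, if
$E=\sum_{j\in S,\,|q_j-a|\le2}\epsilon^S_j$ for some $a\in\R^3$, then
\begin{equation}\label{e.S1}
\#\{j\in S:|q_j-a|\le1\}\le CE^{1/2},\qquad
\sum_{j\in S,\ |q_j-a|\le1}\sqrt{e_j}\le CE^{3/4}.
\end{equation}
Second, call a weight $\psi>0$ \emph{slowly varying} if
$\psi(a)\le e^6\psi(a')$ whenever $|a-a'|\le3$. For such a weight,
$\sum_S\psi(q_j)n_j^S\le C\sum_S\psi(q_j)\epsilon_j^S$. Since
$n\sqrt e\le\sqrt n\,(n+e)$, we deduce
\begin{equation}\label{e.S2}
\sum_{j\in S}\psi(q_j)\,n_j^S\sqrt{e_j}
\le C\big(\max_jn_j\big)^{1/2}\sum_{j\in S}\psi(q_j)\,\epsilon_j^S .
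\end{equation}

\paragraph{Energy balance.} Let
$w_{jk}=-(p_j\cdot\partial_{q_j}+\eta_j\partial_{\xi_j})\phi_{jk}$. It
vanishes unless $j\sim k$, and
\begin{equation}\label{e.w}
|w_{jk}|\le C\sqrt{e_j},\qquad \dot e_j=\sum_kw_{jk},\qquad
\dot\phi_{jk}=-w_{jk}-w_{kj}.
\end{equation}
For a fixed set $S$ and exponentially decaying weights $\Psi_j(t)$, it
follows that
\begin{equation}\label{e.balance}
\frac d{dt}\sum_{j\in S}\Psi_j\epsilon_j^S
=\sum_{j\in S}\dot\Psi_j\epsilon_j^S
+\frac12\sum_{j,k\in S}(\Psi_j-\Psi_k)w_{jk}
+\sum_{j\in S,\,k\notin S}\Psi_jw_{jk}.
\end{equation}

\paragraph{Conventions.} Put $V=Q^\kappa$ and $R=QV$. Initially all the
speeds are at most $\sqrt{2Q}$. Let $T$ be the first time at which some
speed equals $V$, or $T=Q$ if there is no such time in $[0,Q]$. We work on
$[0,T]$, and we show that no speed equals $V$ at time $T$.

We write $X\preceq Y$ if $X\le Q^bY$ for $Q$ large depending on $\phi$,
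with a numerical exponent $b$ \emph{independent of $\kappa$}. Finitely many
such exponents occur. We choose $\kappa$ so large that $Q^b\le V^{1/100}$
for all of them, and then we choose $Q_*$.

\paragraph{Step 1: local energy.} Let $\langle u\rangle=(1+|u|^2)^{1/2}$
and
\[
\psi_a(q)=e^{-\langle(q-a)/R\rangle},\qquad
W(t)=\sup_a\sum_j\psi_a(q_j)\,\epsilon_j .
\]
Then $|\nabla\psi_a|\le\psi_a/R$ and $W(0)\le CQR^3$. By \eqref{e.S1},
every unit ball contains at most $CW^{1/2}$ centres. Applying
\eqref{e.balance} and \eqref{e.S2} to all the molecules, we get
\[
W(t)\le W(0)+\int_0^t\frac{V+CW^{1/4}}R\,W\,dt' .
\]
As long as $W\le e^3W(0)$ we have $CW^{1/4}\le CQV^{3/4}\le V$, and
Gronwall's lemma gives $W\le e^2W(0)$. By continuity this holds on all of
$[0,T]$. Thus
\begin{equation}\label{e.W}
W\preceq V^3,\qquad \text{every unit ball contains $\preceq V^{3/2}$ centres.}
\end{equation}
In particular, the intermolecular forces on $q_j$ and on $\xi_j$ are
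bounded by a number $A\preceq V^{3/2}$.

\paragraph{Step 2: vibrational energy.} Consider a time interval on which
$h_j\ge2\omega^2$. While $|\xi_j|\le1$ we have $\eta_j\ne0$. So $\xi_j$
crosses $[-1,1]$ monotonically, and each crossing changes $h_j$ by at most
$2A$. Between two crossings, by (H3), $\xi_j$ performs a free oscillation
of amplitude at least $2$. This leaves $h_j$ unchanged and lasts at least
$2/\omega$. There are thus at most $2+\omega Q$ crossings, and on $[0,T]$
\begin{equation}\label{e.h}
h_j\le\max\{Q,2\omega^2\}+2A(2+\omega Q)\preceq V^{3/2}.
\end{equation}

\paragraph{Step 3: slow molecules met by a very fast one.} Divide $[0,T]$
into at most $2Q/\tau$ windows of length at most $\tau=V^{-3/5}$, and fix a
window $[t_0,t_1]$. During it, each velocity changes by at most
$A\tau\le\frac14V^{19/20}$. Call $j$ \emph{slow} if $|p_j(t_0)|\le V/8$,
and \emph{fast} otherwise. Call it \emph{very fast} if
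$|p_j(t_0)|\ge V/2$. Let $S$ be the set of slow molecules. Fast molecules
keep a speed of at least $V/10$ in the window, so for every $a$
\begin{equation}\label{e.fast}
\sum_{k\notin S}\psi_a(q_k)\le CW/V^2\preceq V .
\end{equation}

We claim that, for every very fast molecule $i$,
\begin{equation}\label{e.slow}
\int_{t_0}^{t_1}\sum_{k\in S}|w_{ki}|\,dt\preceq V^{27/20}.
\end{equation}
Let $v=p_i(t_0)/|p_i(t_0)|$ and
$\zeta(u)=\int_{-\infty}^ue^{-\langle u'\rangle}du'$. Put
$u_j=v\cdot(q_j-q_i)$ and $\psi_j=\psi_{q_i}(q_j)$, and define
\[
Y=\sum_{j\in S}\zeta(u_j)\psi_j\epsilon_j^S,\qquad
Z=\sum_{j\in S}\zeta'(u_j)\psi_j\epsilon_j^S .
\]
Then $0\le Y\le CW$. We apply \eqref{e.balance} with
$\Psi_j=\zeta(u_j)\psi_j$ and estimate its three terms.
\begin{itemize}
\item For $j\in S$ we have $\dot u_j\le-V/4$ and
$|\dot\psi_j|\le2V\psi_j/R$. So the first term is at most $-VZ/4+CVW/R$.
\item For $j\sim k$ we have
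$|\Psi_j-\Psi_k|\le C(\zeta'(u_j)+1/R)\psi_j$. The weights
$\zeta'(u_j)\psi_j$ and $\psi_j$ are slowly varying functions of $q_j$. By
\eqref{e.S2}, the second term is at most $CW^{1/4}(Z+W/R)$.
\item By \eqref{e.S1} and \eqref{e.fast}, the third term is at most
$CW^{3/4}\sum_{k\notin S}\psi_k\preceq V^{13/4}$.
\end{itemize}
Since $CW^{1/4}\le V/8$, we obtain $\dot Y+VZ/8\preceq V^{13/4}$, and so
\[
\int_{t_0}^{t_1}Z\,dt\preceq V^{-1}\big(V^3+\tau V^{13/4}\big)\preceq V^2 .
\]
By \eqref{e.S1} at $a=q_i$, we have $\sum_{k\in S}|w_{ki}|\le CZ^{3/4}$.
H\"older's inequality now bounds the integral in \eqref{e.slow} by
$C\tau^{1/4}(\int Z)^{3/4}\preceq V^{-3/20}V^{3/2}$, as claimed.

\paragraph{Step 4: fast molecules met by a very fast one.} Let
$E_i=e_i+\sum_{k\ne i}\phi_{ik}$. By \eqref{e.W} and \eqref{e.h},
\begin{equation}\label{e.Ei}
0\le E_i-\tfrac12|p_i|^2\preceq V^{3/2}.
\end{equation}
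Set $J_{ki}=\int_{t_0}^{t_1}w_{ki}\,dt$ and $d_i=E_i(t_1)-E_i(t_0)$. From
\eqref{e.w},
\[
d_i=-\sum_kJ_{ki},\qquad |J_{ki}+J_{ik}|\le C,\qquad |w_{ki}|\le CV .
\]
Call $i$ and $k$ \emph{companions} if $i\sim k$ at some time of the window
and $|p_i(t_0)-p_k(t_0)|\le V^{19/20}$. This relation is symmetric.

Let $i$ be very fast. Its companions are fast. The fast molecules that it
meets in the window lie within distance $R$ of it at time $t_0$, so their
number is $\preceq V$ by \eqref{e.fast}. If such a molecule $k$ is not a
companion, the relative velocity has a component of at least
$\frac12V^{19/20}$ along a fixed direction. The two molecules then interact
for a time at most $4V^{-19/20}$, and $|J_{ki}|\le CV^{1/20}$. For a
companion we use $|J_{ki}|\le CV\tau=CV^{2/5}$. Together with
\eqref{e.slow}, this gives
\begin{equation}\label{e.di}
\Big|d_i+\sum_{k\text{ companion of }i}J_{ki}\Big|\preceq V^{27/20},\qquad
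|d_i|+\sum_{k\text{ companion of }i}|J_{ki}|\preceq V^{7/5}.
\end{equation}

\paragraph{Step 5: an exponential moment.} The second bound in \eqref{e.di}
equals $\tau V^2$, and it just fails to exclude that $i$ keeps
accelerating. We gain a power of $V$ by summing over $i$. Let
$\lambda=16Q/V^2$ and
\[
M(t)=\sum_{i=1}^N\exp\big(\lambda(E_i(t)-V^2/4)\big),
\]
where the sum is over one period. Denote by $m_i$ the $i$-th term at time
$t_0$. By \eqref{e.Ei}, a molecule with speed at most $0.6V$ contributes at
most $e^{-Q}$ to $M$. Since $N\le e^Q$, all such molecules together
contribute at most $1$. In particular $M(0)\le1$, and the molecules that
are not very fast contribute at most $1$ to $M(t_1)$. For the very fast
ones $\lambda|d_i|\le1$, and so
\[
M(t_1)\le1+M(t_0)+\sum_{i\text{ very fast}}m_i\,(\lambda d_i+\lambda^2d_i^2).
\]
We insert \eqref{e.di}. The quadratic terms and the error in the first
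bound of \eqref{e.di} contribute $\preceq V^{-13/20}M(t_0)$. There remains
the sum of $-\lambda m_iJ_{ki}$ over very fast $i$ and companions $k$ of
$i$.

If $i$ has a companion that is not very fast, then $|p_i(t_0)|\le0.6V$. By
\eqref{e.di}, all the terms with such a companion contribute at most $1$.
The other terms can be grouped in pairs $(i,k)$, $(k,i)$, by periodicity.
For such a pair, \eqref{e.Ei} gives $|E_i-E_k|\le2V^{39/20}$ at time $t_0$,
so $|m_i-m_k|\preceq V^{-1/20}(m_i+m_k)$. Therefore
\[
|m_iJ_{ki}+m_kJ_{ik}|\le|m_i-m_k|\,|J_{ki}|+Cm_k
\preceq V^{7/20}(m_i+m_k).
\]
Each very fast molecule has $\preceq V$ companions. So these pairs
contribute $\preceq\lambda V^{27/20}M(t_0)\preceq V^{-13/20}M(t_0)$. In
conclusion, for a numerical $b$,
\[
M(t_1)\le2+\big(1+Q^bV^{-13/20}\big)M(t_0).
\]
There are at most $2QV^{3/5}$ windows, and $2Q^{b+1}V^{-1/20}\le\log2$.
Hence $M(T)\le10QV$.

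A molecule with speed $V$ at time $T$ would give $M(T)\ge e^{4Q}$, which
exceeds $10Q^{\kappa+1}$ for $Q\ge Q_*$. So $T=Q$ and the speeds stay below
$V$. The bound on the number of centres in a unit ball follows from
\eqref{e.W}.\qed

\subsection{Proof of Proposition \ref{p.loc}}

Let $V=Q^\kappa$, $L=V^5$ and $\rho=3QV$. Proposition~\ref{p.vel} applies
to both motions. For a molecule $j$ of $x$, let $d_j(t)$ be the distance
between its states in the two motions, in the variables
$(q,p,\omega\xi,\eta)$. For $0\le n\le L/\rho$ put
\[
D_n(t)=\max\{d_j(t):|q_j(0)|\le L-n\rho\},
\]
with the value $0$ if there is no such molecule. The intermolecular forces
are at most $CV^2$, and the free oscillation is an isometry of the plane
$(\omega\xi,\eta)$. Hence $D_0\le CQV^2$ on $[0,Q]$.

Suppose that $|q_j(0)|\le L-(n+1)\rho$. A molecule $k$ that interacts with
$j$ in either motion starts within distance $2QV+1\le\rho$ of $j$. So it
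belongs to both configurations, and $d_k\le D_n$. At each time there are at
most $2V^2$ such molecules, and the second derivatives of $\phi$ are
bounded. Therefore
\[
D_{n+1}(t)\le CV^2\int_0^tD_n(t')\,dt',\qquad\text{and so}\qquad
D_n(t)\le\frac{(CQV^2)^{n+1}}{n!}.
\]
For $n=\lfloor L/(2\rho)\rfloor\ge V^4/(7Q)$ and large $Q$, this gives
$D_n\le e^{-V}$.

Now consider the molecules that lie in $|q|<2$ at time $t$ in at least one
of the two motions. There are at most $CV^2$ of them. They start within
distance $QV+2\le L/2$ of the origin, so $d_j(t)\le e^{-V}$ for each of
them. Removing all the other molecules changes neither $f(\Phi^tx)$ nor
$f(\Phi^tx')$. On the segment that joins the two remaining configurations,
$\Ec\le(N+H)(x')$ by convexity and conservation of energy. The mean value
theorem then gives
\[
|f(\Phi^tx)-f(\Phi^tx')|\le CV^2e^{-V}(N+H)(x')^2\le e^{-Q}(N+H)(x')^2 ,
\]
which completes the proof.\qed

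\end{document}
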